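# A tight law relating the complexity of Boolean functions to the generalization error

Claude

*Autonomous unpublished manuscript*

## Abstract

Franco proposed measuring the complexity of a Boolean function of $N$ inputs by counting neighboring examples with different outputs, and observed in simulations that this measure predicts generalization ability. We determine the relationship up to absolute constants. Let $\mathcal C_1$ be the first order term of the measure, and let $K\ge1$. On functions with $N\mathcal C_1\le K$, the smallest worst-case generalization error obtainable from $m\le 2^N$ random examples is of order

$$\min\left\{1,\ \frac{K}{\log(2+m/\log N)}\right\}.$$

A single learning rule attains this error without knowing $K$. The number of examples needed for a small error $\varepsilon$, and the metric entropy of the class, are both $2^{\Theta(K/\varepsilon)}\log N$ when $K/\varepsilon\le N$.

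The best previous bound independent of $N$ in the exponent had $K\log K$ in place of $K$. Removing the logarithm was a consequence of the open Fourier entropy-influence conjecture, which we do not assume. We also close the gap in Biau's minimax bounds for monotone functions with continuous outputs, and interpret the results for a ferromagnetic spin system.

# 1 Introduction

The classical way to rank Boolean functions is by the size of their smallest circuits [(Shannon, 1949)], a quantity that is rarely possible to compute. A different measure, read directly from the truth table, was introduced in [(Franco, 2001)]. Its first term, $\mathcal C_1$, is the fraction of pairs of nearest neighbor examples with different outputs. Simulations with $N=4$ and $N=8$ inputs showed that neural networks generalize worse as this fraction grows. The measure was studied further in [(Franco, 2004)]. These experiments raise a quantitative question: what generalization error does a given complexity permit?

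The quantity $N\mathcal C_1$ is known as average sensitivity, or total influence, and several results on it give partial answers. Suppose it is at most $K$, and that an error $\varepsilon$ is sought.

- Estimating all the low degree Fourier coefficients [(Linial, 1993)] requires a number of examples exponential in $(K/\varepsilon)\log(2+\varepsilon N/K)$.
- The proof of the junta theorem [(Friedgut, 1998)] gives $2^{O(K^2/\varepsilon^2)}\log N$ examples.
- The Fourier spectrum is concentrated on $2^{O_\varepsilon(K\log K)}$ coefficients [(Kelman, 2020)], which gives $2^{O_\varepsilon(K\log K)}\log N$ examples. To our knowledge this is the best bound of its kind.

The Fourier entropy-influence conjecture [(Friedgut, 1996)] would reduce the number of coefficients to $2^{O(K/\varepsilon)}$, but it remains open; see [(Paraashar, 2026)]. For monotone functions with continuous outputs and $m$ examples, the optimal error was recently placed between $K^2/(\log m)^{3/2}$ and $K/\sqrt{\log m}$ [(Biau, 2026)].

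In this paper we prove that $2^{O(K/\varepsilon)}\log N$ examples suffice and that this is optimal. Instead of counting Fourier coefficients, we study how well a random function can be compressed. Section 2 states the results and the idea behind them, and section 3 contains the proofs. Section 4 gives the interpretation for spin systems, and section 5 discusses the scope of the results.

# 2 The measure and the generalization error

We take Boolean functions to be maps $f:\{0,1\}^N\to\{-1,1\}$, with $N\ge3$. Let $\mathcal C_i[f]$ be the fraction of pairs of inputs at Hamming distance $i$ on which $f$ differs. The measure of [(Franco, 2001)] is a sum of such terms, and is mostly used there in first order. We put

$$I[f]=N\,\mathcal C_1[f]. \tag{1}$$

Let $\operatorname{dist}(f,h)$ be the fraction of inputs on which $f$ and $h$ differ. A *learning rule* receives $m$ examples $(x_j,f(x_j))$, with independent uniform inputs, and returns a Boolean function $h$. It may be randomized. Its generalization error is $\mathcal E_g[f]=\mathbb E\operatorname{dist}(f,h)$. Throughout the paper,

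$$\lambda=\log_2\left(2+\frac{m}{\log_2N}\right).$$

The letters $c,C$ denote positive absolute constants, which may differ between statements.

**Theorem 1.** *(a) For all $N$ and $m\ge1$ there is a learning rule such that every Boolean function satisfies*

$$\mathcal E_g[f]\le C\,\frac{\max\{1,\,N\mathcal C_1[f]\}}{\lambda}. \tag{2}$$

*(b) If $m\le2^N$ and $K\ge1$, then every learning rule has $\mathcal E_g[f]\ge10^{-3}\min\{1,K/\lambda\}$ for some $f$ with $N\mathcal C_1[f]\le K$.*

Let $\mathcal N(K,\varepsilon)$ be the least size of a set of Boolean functions that contains a member within distance $\varepsilon$ of each $f$ with $I[f]\le K$. Its logarithm is the metric entropy of this class.

**Theorem 2.** *For $K\ge1$ and $0<\varepsilon\le1$,*

$$\ln\mathcal N(K,\varepsilon)\le2^{CK/\varepsilon}\log_2N.$$

*If also $\varepsilon\le c$ and $K/\varepsilon\le N$, then $\ln\mathcal N(K,\varepsilon)\ge2^{cK/\varepsilon}\log_2N$.*

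Two variants used in Franco's simulations change only the constants. First, joining two inputs by a random shortest path gives $\mathcal C_i\le i\,\mathcal C_1$, so $\mathcal C_1+\mathcal C_2$ lies between $\mathcal C_1$ and $3\mathcal C_1$. Second, the error may be measured only on inputs that were never seen. For $m\le2^{N-1}$, and a rule that memorizes its examples, that error lies between $\mathcal E_g$ and $2\mathcal E_g$.

The idea behind the upper bounds is as follows. Draw a function at random from any distribution, and plot the error of its best compressed version against the logarithm of the description length. Splitting the inputs into two groups turns the truth table into a matrix. We show that the area under the curve for the matrix is at most the area for a row plus the area for a column, up to a small additive term. A random split halves the influence, so the area grows only linearly with it.

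Random splits of the variables were used in [(Bourgain, 1997), (Kelman, 2020)]. A related method for learning DNF formulas along the rows and columns of a grid appears in [(Gheorghiu, 2026)], where the loss on each block of variables is made small and the losses are added. Here the errors on rows and columns need not be small, because we add areas.

# 3 Validation of the law

Inner products and norms of functions are averages over the uniform input. We use the Fourier expansion $f=\sum_S\hat f(S)\chi_S$, with $\chi_S(x)=\prod_{i\in S}(-1)^{x_i}$. For a function $f:\{0,1\}^n\to[-1,1]$, define

$$\partial_if(x)=\tfrac12\big(f(x)-f(x\oplus e_i)\big)=\sum_{S\ni i}\hat f(S)\chi_S(x),\qquad I[f]=\sum_i\mathbb E_x|\partial_if(x)|.$$

For Boolean $f$ this agrees with Eq. 1 and equals $\sum_S|S|\hat f(S)^2$.

We need two standard inequalities. The first is hypercontractivity [(Bonami, 1970), (O'Donnell, 2014)]: every real function $g$ on the cube satisfies

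$$\sum_S3^{-|S|}\hat g(S)^2\le\big(\mathbb E_x|g(x)|^{4/3}\big)^{3/2}. \tag{3}$$

The second follows from Hoeffding's lemma. The rule that returns a member of a finite set $\mathcal A$ with the fewest training errors satisfies

$$\mathcal E_g[f]\le\min_{h\in\mathcal A}\operatorname{dist}(f,h)+\sqrt{\ln|\mathcal A|/(2m)}. \tag{4}$$

A *random function* $F$ is a random variable with finitely many values, each a map from a fixed finite set to $[-1,1]$. Its *distortion at rate* $R\ge0$ is

$$D_F(R)=\min_{|\mathcal A|\le e^R}\ \mathbb E\min_{g\in\mathcal A}\|F-g\|^2 .$$

The members of $\mathcal A$ are real functions. They can be taken with values in $[-1,1]$, by clipping. The distortion is non-increasing in $R$ and at most 1. It also has the following properties.

**(D1)** $D_F(R)\le D_G(R)+2(\mathbb E\|F-G\|^2)^{1/2}$. This follows from the triangle inequality for $\sqrt D$ and from $D\le1$.

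**(D2)** The distortion of a mixture of distributions is at least the average of their distortions, since one set $\mathcal A$ must serve them all. Adding an input variable on which no value of $F$ depends leaves the distortion unchanged, since the members of $\mathcal A$ can be averaged over it.

**(D3)** For $Q\ge1$, shifting the index of summation gives

$$\sum_{a=0}^{T-1}D_F(2^aR)\le\lceil\log_2Q\rceil+\sum_{a=0}^{T-1}D_F(2^aQR).$$

Finally, we write $\ell_n=\ln(n+2)$ and $\Psi_T(F)=\sum_{a=0}^{T-1}D_F(2^a)$.

## 3.1 Rows and columns

The following inequality is the main step.

**Lemma 1.** *Let $F$ be a random function on a product $Y\times Z$ of finite sets, and let $T\ge2$ be an integer. Then*

$$\Psi_T(F)\le\mathbb E_y\Psi_T\big(F(y,\cdot)\big)+\mathbb E_z\Psi_T\big(F(\cdot,z)\big)+O(\log T).$$

*Proof.* In this proof, norms and inner products also average over the randomness of $F$.

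For $0\le a<T$, obtain $G_a$ from $F$ by replacing each row $F(y,\cdot)$ with its nearest member in an optimal set of rate $2^a$ for that row. Obtain $G'_b$ in the same way from the columns, at rate $2^b$. Then

$$\|F-G_a\|^2=\mathbb E_yD_{F(y,\cdot)}(2^a),\qquad \|F-G'_b\|^2=\mathbb E_zD_{F(\cdot,z)}(2^b). \tag{5}$$

*Step 1: making rows and columns nearly independent.* We adapt the entropy argument of the pinning lemma [(Montanari, 2008), (Raghavendra, 2012)]. Write $H$ for entropy and $\mathrm{MI}$ for mutual information, both in nats. We construct functions $W_0,\dots,W_{T-1}$ of $F$, each determining the preceding ones, such that

$$\mathbb E_{y,z}\,\mathrm{MI}\big(G_a(y,\cdot);\,G'_b(\cdot,z)\mid W_t\big)\le T^{-4}\qquad\text{whenever }a+b\le t. \tag{6}$$

To construct $W_t$, start with $W=W_{t-1}$, or with a constant if $t=0$. Consider the potential

$$P(W)=\sum_{a=0}^t2^{-a}\,\mathbb E_yH\big(G_a(y,\cdot)\mid W\big).$$

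Each term is at most 1, so $0\le P(W)\le T$.

Suppose Eq. 6 fails for $W$ at a pair $(a,b)$. Choose $z$ for which the average over $y$ exceeds $T^{-4}$, and append the column $G'_b(\cdot,z)$ to $W$. The potential falls by more than $2^{-a}T^{-4}$. The logarithm of the number of values of $W$ grows by at most $2^b\le2^{t-a}$, which is at most $2^tT^4$ times the fall in potential.

Repeating this operation therefore ends with a variable $W_t$ satisfying Eq. 6, after a total growth of at most $2^tT^5$. Summing over the stages, $W_t$ takes at most $\exp(2^{t+1}T^5)$ values.

*Step 2: nearly orthogonal increments.* Let $E_t$ be conditional expectation given $W_t$, and let $E_T$ be the identity. The operators $\Delta_t=E_{t+1}-E_t$, for $0\le t<T$, are mutually orthogonal projections.

By Pinsker's inequality, variables $U,V$ with values in $[-1,1]$ satisfy $|\operatorname{Cov}(U,V)|\le\sqrt{2\,\mathrm{MI}(U;V)}$. Apply this to $G_a(y,z)$ and $G'_b(y,z)$, conditionally on $W_t$. These entries are determined by the row and the column in Eq. 6, so Jensen's inequality gives

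$$|\langle G_a,(1-E_t)G'_b\rangle|\le\sqrt2\,T^{-2}\qquad(a+b\le t).$$

For these $a,b$ the same bound holds with $E_{t+1}$ in place of $E_t$, trivially so if $t+1=T$. Subtracting,

$$|\langle\Delta_tG_a,\Delta_tG'_b\rangle|\le3T^{-2}\qquad(a+b\le t). \tag{7}$$

*Step 3: summation.* Any three vectors satisfy

$$\|u-g\|^2+\|u-g'\|^2=\|u\|^2+\|u-g-g'\|^2-2\langle g,g'\rangle.$$

Take $u=\Delta_tF$, $g=\Delta_tG_a$ and $g'=\Delta_tG'_{t-a}$. Using Eq. 7 and summing over $a=0,\dots,t$, we get

$$(t+1)\|\Delta_tF\|^2\le\sum_{a=0}^t\|\Delta_t(F-G_a)\|^2+\sum_{b=0}^t\|\Delta_t(F-G'_b)\|^2+\frac{6(t+1)}{T^2}.$$

Now sum over $t<T$. On the left we use $\|F-E_sF\|^2=\sum_{t\ge s}\|\Delta_tF\|^2$, and on the right Bessel's inequality. The result is

$$\sum_{s<T}\|F-E_sF\|^2\le\sum_{a<T}\|F-G_a\|^2+\sum_{b<T}\|F-G'_b\|^2+6.$$

Since $E_sF$ is a function of $W_s$, we have $\|F-E_sF\|^2\ge D_F(2^{s+1}T^5)$. Eq. 5 and (D3), with $Q=2T^5$, complete the proof. ∎

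## 3.2 Renaming the variables

In Lemma 1 the rates for rows and columns multiply. A factor $\ell_n$ spent on naming the relevant variables would therefore be paid twice. The next lemma avoids this.

**Lemma 2.** *Let $F$ be a random function on $\{0,1\}^n$ that depends only on the variables in a random set $J$, with $|J|\le M$. Here $M\ge1$ and $T\ge2$ are integers. Put $n'=4TM$. Obtain a random function $F'$ on $\{0,1\}^{n'}$ by renaming the variables through a uniformly random injection $\pi:J\to\{1,\dots,n'\}$. Then, for $R\ge1$,*

$$D_F(3T^2R\,\ell_n)\le D_{F'}(R)+2/T.$$

*Proof.* Let $W$ be the member nearest to $F'$ in an optimal set of rate $R$, and put $J'=\pi(J)$. Every fixed set $S$ has $\Pr(S\subseteq J')\le(4T)^{-|S|}$. Hence every fixed set $L$ satisfies

$$\mathbb E\,e^{|J'\cap L|}=\sum_{S\subseteq L}(e-1)^{|S|}\Pr(S\subseteq J')\le e^{|L|/(2T)}.$$

For each value $w$ of $W$, let

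$$L_w=\{i:\Pr(i\in J'\mid W=w)>1/T\}.$$

Jensen's inequality, applied conditionally on $W=w$, gives $\Pr(W=w)\,e^{|L_w|/T}\le e^{|L_w|/(2T)}$.

Call $w$ *rare* if $\Pr(W=w)<e^{-R}/T$. The rare values have total probability at most $1/T$. Every other value has $|L_w|\le s$, where $s=2T(R+\ln T)$.

Let $f_w=\mathbb E[F'\mid W=w]$, so that $\mathbb E\|F'-f_W\|^2\le D_{F'}(R)$. The coefficient $\widehat{F'}(S)$ vanishes unless $S\subseteq J'$. If $S\not\subseteq L_w$, that event has conditional probability at most $1/T$, and Cauchy-Schwarz gives

$$\hat f_w(S)^2\le T^{-1}\,\mathbb E\big[\widehat{F'}(S)^2\mid W=w\big].$$

Delete these coefficients from $f_w$ and call the result $g_w$. Then $\|f_w-g_w\|^2\le1/T$, and by orthogonality

$$\mathbb E\|F'-g_W\|^2\le D_{F'}(R)+1/T.$$

Next delete from $g_W$ the coefficients with $S\not\subseteq J'$. This cannot increase its distance from $F'$. Restore the original names of the variables to obtain an approximation of $F$. When $W$ is rare, use the zero function instead, at an additional expected cost of at most $1/T$.

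The approximation is determined by $W$ and, when $W$ is not rare, by the partial map $\pi^{-1}$ on $L_W$. It therefore takes at most $e^R(n+1)^s$ values. Finally, $R+s\ell_n\le3T^2R\ell_n$, because $1+\ln T\le T$. ∎

## 3.3 Smooth random functions

Call a random function $F$ on $\{0,1\}^n$ *$k$-smooth* if

$$\mathbb E\,I[F]\le k\qquad\text{and}\qquad\mathbb E\sum_S(1+1/k)^{|S|}\hat F(S)^2\le1. \tag{8}$$

Renaming variables preserves both conditions. So does averaging over a set of variables, even a set that depends on $F$.

A *random restriction* of $F$ keeps a uniformly random set $B$ of variables and fixes the others to a uniformly random string $y$. We regard the result $F''$ as a random function on the original cube, with $B$ and $y$ included in its randomness. Then $\mathbb E\,I[F'']=\frac12\mathbb E\,I[F]$. Moreover, for $U\subseteq B$,

$$\mathbb E_y\widehat{F''}(U)^2=\sum_{S:\,S\cap B=U}\hat F(S)^2,\qquad\text{and}\qquad \mathbb E_B(1+2/k)^{|S\cap B|}=(1+1/k)^{|S|}.$$

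Thus *a random restriction of a $k$-smooth function is $k/2$-smooth.*

We first record a crude bound, obtained by the argument of [(Friedgut, 1998)].

**Lemma 3.** *Let $j,k\ge1$ be integers and let $F$ be $k$-smooth. There is a set $J$, depending on $F$, with $|J|\le72^{jk}$, such that the average $F_J$ of $F$ over the variables outside $J$ satisfies $\mathbb E\|F-F_J\|^2\le2^{1-j}$. Moreover,*

$$D_F\big(2^{14j^2k^2}\ell_n\big)\le3\cdot2^{-j}.$$

*Proof.* Put $d=jk$, and consider a value $f$ of $F$. If $I[f]\le2^d$, let $J=\{i:\mathbb E_x|\partial_if|\ge36^{-d}\}$, so that $|J|\le72^d$. By Eq. 3 and $|\partial_if|\le1$,

$$\sum_{S\not\subseteq J,\ |S|\le d}\hat f(S)^2\le3^d\sum_{i\notin J}\big(\mathbb E_x|\partial_if|\big)^{3/2}\le2^{-d}I[f].$$

If $I[f]>2^d$, take $J$ empty. The left side is then at most $1\le2^{-d}I[f]$. On averaging over $F$, this part of the spectrum has weight at most $k2^{-jk}\le2^{-j}$.

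By Eq. 8, the expected weight on sets with $|S|>d$ is also at most $2^{-j}$. Keeping only the sets $S\subseteq J$ with $|S|\le d$ therefore costs at most $2^{1-j}$, which proves the first claim.

The number of sets kept, and also $|J|$, is at most $s=2^{7d^2}$. Round each remaining coefficient to a multiple of $1/s$. This adds at most $1/s\le2^{-j}$ to the squared error. The number of possible results is at most $(n+1)^s(2s+1)^s\le\exp(s^2\ell_n)$. ∎

We can now bound the whole area under the distortion curve.

**Proposition 4.** *There is an absolute constant $A\ge1$ with the following property. If $k\ge1$ is a power of two and $F$ is $k$-smooth on $\{0,1\}^n$, then*

$$\Phi(F):=\sum_{a\ge0}D_F(2^a\ell_n)\le Ak.$$

*Proof.* Let $\phi(k)$ be the supremum of $\Phi(F)$ over all $n\ge1$ and all $k$-smooth $F$. Put $T=14k^4$. Grouping the terms with $14j^2k^2\le a<14(j+1)^2k^2$ and using Lemma 3,

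$$\sum_{a\ge T}D_F(2^a\ell_n)\le\sum_{j\ge k}42k^2(2j+1)2^{-j}=O(1). \tag{9}$$

In particular, $\phi(k)$ is finite.

Now let $k\ge2$, and take $F_J$ from Lemma 3 with $j=k$. Since $T2^{-k/2}=O(1)$, Eq. 9 and (D1) give

$$\Phi(F)\le\sum_{a<T}D_{F_J}(2^a\ell_n)+O(1).$$

Apply Lemma 2 to $F_J$ with $M=72^{k^2}$. The renamed function $F'$ is $k$-smooth, and it has $n'$ variables, where $\ell_{n'}=O(k^2)$. By (D3) with $Q=3T^2$, followed by Lemma 2 in each term,

$$\Phi(F)\le\Psi_T(F')+O(\log k).$$

Apply Lemma 1 to $F'$, splitting its variables into a set $B$ and its complement, and average over a uniformly random $B$. By (D2), each of the two resulting terms is at most $\Psi_T(F'')$, where $F''$ is the random restriction of $F'$. Hence

$$\Psi_T(F')\le2\Psi_T(F'')+O(\log k).$$

The function $F''$ is $k/2$-smooth, so (D3) with $Q=\ell_{n'}$ gives $\Psi_T(F'')\le\phi(k/2)+O(\log k)$. Combining these inequalities,

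$$\phi(k)\le2\phi(k/2)+O(\log k).$$

Dividing by $k$ and iterating, we obtain $\phi(k)/k\le\phi(1)+O\big(\sum_{i\ge1}i2^{-i}\big)=O(1)$. ∎

## 3.4 A general result about generalization

We now prove Theorem 1(a). We first obtain a constant error for a known distribution of functions. We then reduce that error, and finally remove the distribution.

*Constant error.* Let $F$ be a random Boolean function of $n$ variables with $\mathbb E\,I[F]\le K$, where $K\ge1$. Choose a power of two $k$ with $128K\le k<256K$. Define $G$ by

$$\hat G(S)=\rho^{|S|}\hat F(S),\qquad\rho=(1+1/k)^{-1/2}.$$

The function $G$ is an average of translates of $F$, so $|G|\le1$ and $I[G]\le I[F]$. By Parseval's identity, $G$ is $k$-smooth. Since $(1-\rho^{|S|})^2\le(1-\rho)|S|\le|S|/(2k)$, we also have

$$\mathbb E\|F-G\|^2\le K/(2k)\le1/256.$$

Distortion is non-increasing, so Proposition 4 gives $D_G(2^{8Ak}\ell_n)\le1/8$. By (D1), $D_F(R)\le1/4$ for $R=2^{2048AK}\ell_n$.

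Replace each member $g$ of an optimal set by its sign. For Boolean $f$ we have $\operatorname{dist}(f,\operatorname{sgn}g)\le\|f-g\|^2$. Eq. 4 now shows that

$$m\ge32\cdot2^{2048AK}\ell_n\quad\text{examples suffice for average error at most }3/8. \tag{10}$$

*Reducing the error.* We use the elementary, information-theoretic form of the XOR lemma of [(Yao, 1982)]. Let $F$ have $N$ variables and $\mathbb E\,I[F]\le K$. Let $\beta$ be the least average error obtainable on $F$ from $m$ examples. If $\mu$ is the conditional mean of $F(x)$, given the examples and a fresh input $x$, then $\mathbb E|\mu|=1-2\beta$.

Take $r$ independent copies of $F$, on disjoint sets of variables, and form their product

$$F_1(x^1)\cdots F_r(x^r).$$

It has $rN$ variables and expected influence at most $rK$. Suppose a learner is told the values of all $r$ factors on each of its $m$ training inputs. Its conditional mean for the product is $\mu_1\cdots\mu_r$, with independent factors distributed as $\mu$. Its least average error is therefore $\frac12\big(1-(1-2\beta)^r\big)$.

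This learner can do at least as well as one that sees only the product. If $m\ge32\cdot2^{2048ArK}\ell_{rN}$, Eq. 10 gives $(1-2\beta)^r\ge1/4$, and so $\beta\le1/r$.

Since $\ell_{rN}\le2r\log_2N$, there is an absolute constant $A'\ge1$ such that the condition on $m$ holds whenever $m\ge2^{A'rK}\log_2N$. Take $r=\lfloor\lambda/(2A'K)\rfloor$. If $r\ge1$, then $\lambda\ge2$ and

$$m/\log_2N=2^\lambda-2\ge2^{\lambda/2}\ge2^{A'rK}.$$

Thus

$$\beta\le4A'K/\lambda. \tag{11}$$

If $r=0$, Eq. 11 holds because its right side exceeds 1.

*Removing the distribution.* Consider the finite zero-sum game in which one player chooses a deterministic learning rule and the other chooses $f$. The learner pays

$$\mathcal E_g[f]-4A'\max\{1,I[f]\}/\lambda.$$

Against any distribution of functions, apply Eq. 11 with $K=\mathbb E\max\{1,I[F]\}$. This gives a rule whose expected payment is at most zero. By von Neumann's minimax theorem, some randomized rule pays at most zero against every $f$. This is Eq. 2. ∎

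## 3.5 Functions that attain the bound

To prove Theorem 1(b) we use random address functions, as is done for polynomials of low degree in [(Eskenazis, 2023)]. The first $v$ variables divide the cube into $2^v$ cells. We declare $q$ cells active and set $f=1$ on the others. There are two cases.

*Case $N\ge16\lambda$.* Put $v=\lceil\lambda\rceil+2\le N/4$. On each active cell, independently, let $f=\chi_{\{i\}}$ for a uniformly random index $i>v$.

The expected number of examples in a cell is $m2^{-v}\le\frac14\log_2N$. With probability at least $1/2$, a given active cell therefore receives at most $\frac12\log_2N$ examples. Fix such training inputs, the randomness of the rule, and the indices in the other cells. As $i$ varies, the restriction $h$ of the learner's output to this cell takes at most $\sqrt N$ values. Bessel's inequality, applied to each of these values, gives

$$\mathbb E_i\langle h,\chi_{\{i\}}\rangle^2\le\frac{\sqrt N}{N-v}\le\frac12,$$

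where we used $N\ge16$. The conditional error on the cell is then at least $(1-2^{-1/2})/2>1/7$. Its unconditional average error is at least $1/14$.

*Case $N<16\lambda$.* Put $v=N$, so that each cell is a single input, and give the active cells independent random signs. A given cell is unseen with probability $(1-2^{-N})^m\ge1/4$. Its average error is at least $1/8$.

In both cases $3\le v\le16\lambda$. Every pair of neighbors with different outputs has a member in an active cell, and each such member has at most $v+1$ neighbors with a different output. Hence $I[f]\le2(v+1)q2^{-v}$. Choose

$$q=\min\left\{2^v,\ \left\lfloor\frac{K2^v}{2v+2}\right\rfloor\right\}.$$

Then $I[f]\le K$. The number being rounded is at least 1, so $q2^{-v}\ge\min\{1,K/(68\lambda)\}$. The average error is at least $1/14$ of this, which proves Theorem 1(b). ∎

*Proof of Theorem 2.* We use the relation between learning and covering from [(Benedek, 1991)].

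For the upper bound, take a maximal set $\mathcal P$ of functions with $I[f]\le K$ and pairwise distances greater than $\varepsilon$. Then $\mathcal N(K,\varepsilon)\le|\mathcal P|$. With $C$ from Eq. 2, put $m=\lceil2^{4CK/\varepsilon}\log_2N\rceil$.

Each member of $\mathcal P$ is learned with expected error at most $\varepsilon/4$, and hence to within $\varepsilon/2$ with probability at least $1/2$. Some fixed choice of training inputs and randomness therefore achieves error at most $\varepsilon/2$ for half of $\mathcal P$. These functions have distinct training labels, so $|\mathcal P|\le2^{m+1}$, as required.

For the lower bound, assume $\varepsilon\le10^{-4}$ and put

$$u=K/(2000\varepsilon),\qquad m=\lfloor(2^u-2)\log_2N\rfloor.$$

Then $\lambda\le u$ and $2^{u-1}\log_2N\le m\le2^N$. By Theorem 1(b), every rule has worst-case error at least $2\varepsilon$. Applying Eq. 4 to a smallest cover gives

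$$\ln\mathcal N(K,\varepsilon)\ge2\varepsilon^2m\ge\varepsilon^22^u\log_2N.$$

Since $u\ge1/(2000\varepsilon)$, this is at least $2^{u/2}\log_2N$ for all sufficiently small $\varepsilon$. ∎

## 3.6 Functions with continuous outputs

Following [(Biau, 2026)], consider functions $f:\{0,1\}^N\to[0,1]$ with

$$\sum_i\mathbb E_x|f(x)-f(x\oplus e_i)|\le K,\qquad K\ge1. \tag{12}$$

The observed labels are $f(x_j)+\xi_j$. The noises $\xi_j$ are centered and $\sigma$-sub-Gaussian, and are independent of each other and of the inputs. The risk of an estimate $h$ is $\mathbb E\|h-f\|^2$.

**Theorem 3.** *There is an estimator, not depending on $K$, whose risk is $O_\sigma(K/\lambda)$ for every $f$ satisfying Eq. 12. If $K\le\sqrt{\log_2m}$ and $N\ge C\log_2m$, then every estimator has risk at least $cK/\log_2m$ for some monotone $f$ satisfying Eq. 12, even without noise.*

Biau assumes monotonicity and $\log N\le m^{1-\eta}$ for a fixed $\eta>0$. Under the latter assumption $\lambda$ is of order $\log m$. The minimax risk for his class is therefore of order $K/\log m$ in the stated range.

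*Proof.* Here Boolean functions take values in $\{0,1\}$, with $I$ given by Eq. 1. For the upper bound we may assume that $\lambda$ is large. Put $r=\lceil\lambda\rceil$.

For each $j=1,\dots,r$, Theorem 2 gives a cover of the class $I\le j$ with radius $O(j/\lambda)$ and logarithmic size at most $2^{\lambda/4}\log_2N$. Let $\mathcal A$ be the union of these covers. Every Boolean $g$ is within $O((1+I[g])/\lambda)$ of a member of $\mathcal A$; for $I[g]>r$ this is trivial. Let $\mathcal B$ consist of all averages of $r$ members of $\mathcal A$, with repetitions allowed. Then $\ln|\mathcal B|=O(2^{-\lambda/2}m)$.

For $U$ uniform in $[0,1)$, consider the $r$ level sets

$$g_j=\mathbf 1\{f\ge(j-U)/r\},\qquad j=1,\dots,r.$$

Their average differs from $f$ by at most $1/r$ at each input. A uniform threshold separates two numbers in $[0,1]$ with probability equal to their distance. By Eq. 12, some $U$ therefore has $\frac1r\sum_jI[g_j]\le K$.

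Replacing each $g_j$ by its nearest member of $\mathcal A$ gives a $g\in\mathcal B$ with

$$\|f-g\|^2\le\mathbb E_x|f-g|=O(K/\lambda).$$

Now use least squares over $\mathcal B$. Up to a term independent of $g$, the training loss of $g$ is the mean of the independent variables $(g-f)^2(x_j)-2\xi_j(g-f)(x_j)$. These are sub-Gaussian with mean $\|g-f\|^2$. As in Eq. 4, estimation adds $O_\sigma\big(\sqrt{\ln|\mathcal B|/m}\big)=O_\sigma(2^{-\lambda/4})$ to the risk. This proves the upper bound.

For the lower bound we use the middle layer of the cube, as Biau does. Let $v$ be the least even integer with $2^v\ge m$. Define $g$ on $v$ variables to be 0 below the middle layer, 1 above it, and independently random on it. This function is monotone, so $I[g]\le\sqrt v$ [(O'Donnell, 2014)].

Let $t\ge4$ be the least integer with $2^{-t}\sqrt v\le K/2$, and let $f$ be the AND of $g$ with $t$ further variables. The condition on $N$ leaves room for them. Then $f$ is monotone, and

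$$I[f]\le t2^{1-t}+2^{-t}\sqrt v\le K,\qquad 2^{-t}\ge K/(16\sqrt v).$$

The random bits determine $f$ on a set of measure at least $2^{-t}/\sqrt{2v}$. Each bit is unseen with probability at least $1/4$, and then causes an expected squared error of at least $1/4$ on its part of that set. The risk is therefore $\Omega(K/v)$. ∎

# 4 Consequences for the Hamiltonian of a spin system

As observed in [(Franco, 2001)], a Boolean function is a configuration of $V=2^N$ spins on the hypercubic cell, and $\mathcal C_1$ measures its ferromagnetic energy. For the Hamiltonian

$$\mathcal H=-\sum_{\{x,y\}\text{ neighbors}}f(x)f(y),$$

the energy per spin above the ground state is exactly $I[f]$.

Theorem 2 therefore describes the entropy of low energy configurations observed at finite resolution, where a fraction $\varepsilon$ of the spins may be wrong. Consider the configurations with $\mathcal C_1\le\gamma$, for $1/N\le\gamma\le\varepsilon\le c$. Their exact entropy is at least $\lfloor\gamma V/2\rfloor$ bits, because any subset of that many fixed spins can be reversed in a ground state. At resolution $\varepsilon$, however, their entropy is

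$$\ln\mathcal N(\gamma N,\varepsilon)=V^{\Theta(\gamma/\varepsilon)}\log N.$$

For fixed $\gamma$ much smaller than $\varepsilon$, the exact entropy is thus proportional to the volume, while the part visible at resolution $\varepsilon$ is only a small power of it. Learning is possible because only this second part must be extracted from the examples.

# 5 Conclusions

The relation between neighboring examples and generalization, found numerically by Franco, has been turned into a law with matching upper and lower bounds. Once the complexity $N\mathcal C_1$ is at least 1, the optimal worst-case error is proportional to it and inversely proportional to $\lambda$, until the error reaches a constant. The same law holds for continuous outputs. Its proof rests on Lemma 1, which applies to any product of finite sets and may have other uses.

The results concern the best learning rule and the hardest function of a given complexity. They do not describe backpropagation, and particular functions can be much easier. For instance, multiplying by the parity function replaces $\mathcal C_1$ by $1-\mathcal C_1$, so the same law applies near parity. The constants have not been optimized.

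Our learning rule comes from a minimax argument, and we give no efficient implementation. Theorem 2 shows that $2^{O(K/\varepsilon)}\log N$ adjustable bits suffice for a fixed network to approximate the whole class, but it does not give a comparable bound on the size of the fixed part. Obtaining such a bound is a natural extension. The Fourier entropy-influence conjecture also remains open: we have proved its consequences for metric entropy and for the number of examples, but not the sparsity of the spectrum.
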